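\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathbb A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RE}{\operatorname{Re}}
\numberwithin{equation}{section}
\title{Collapsing of Singular Minimal Models Along the K\"ahler-Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a projective variety with log terminal singularities and semi-ample canonical divisor. For every $k$ we obtain $C^k$ convergence of the normalized K\"ahler-Ricci flow on the regular part of $X$ to the twisted K\"ahler-Einstein metric of the canonical model, away from a thin subset of the base. The general fiber may have arbitrary log terminal singularities. This carries the higher order collapsing estimates of Gill and Hein-Lee-Tosatti from smooth minimal models to singular ones.
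\end{abstract}

\section{Introduction}

Let $X$ be a normal projective variety of dimension $m+n$ with log terminal singularities and semi-ample canonical divisor. Let $f:X\to Y$ be the Iitaka fibration onto the canonical model, and assume that $m=\dim Y$ and $n$ are positive. The general fiber $X_b=f^{-1}(b)$ is a log terminal Calabi-Yau variety. Write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$.

For a K\"ahler form $\omega_0$ on $X$, the normalized K\"ahler-Ricci flow
\begin{equation}\label{flow}
\frac{\partial}{\partial t}\omega=-\operatorname{Ric}(\omega)-\omega,\qquad \omega|_{t=0}=\omega_0
\end{equation}
has a unique weak solution for all time, smooth on $X_\reg$ for $t>0$ \cite{ST3,BG}. The base carries a twisted K\"ahler-Einstein metric $\omega_\can$, smooth on a Zariski open set \cite{ST2,EGZ2}. A general fiber carries a singular Ricci-flat metric $\omega_b\in[\omega_0|_{X_b}]$ \cite{EGZ1}. Our main result is the following.

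\begin{theorem}\label{main}
There is a nonempty Zariski open set $Y^\circ\subset Y$ such that the following holds as $t\to\infty$.
\begin{enumerate}[(a)]
\item The potential of $\omega(t)$ converges to that of $f^*\omega_\can$, uniformly over compact subsets of $Y^\circ$.
\item For every $k$ and every open $U\Subset Y^\circ$ there is a proper algebraic subset $\Sigma\subset Y$ such that $\omega(t)\to f^*\omega_\can$ in $C^k$ on compact subsets of $X_\reg\cap f^{-1}(U\setminus\Sigma)$.
\item For $b\in U\setminus\Sigma$, $e^t\omega(t)|_{X_b}\to\omega_b$ in $C^k$ on compact subsets of $(X_b)_\reg$.
\end{enumerate}
In particular, all derivatives converge along the regular part of a very general fiber.
\end{theorem}

The problem goes back to Song and Tian \cite{ST1,ST2}. For smooth $X$, Gill \cite{Gi} proved $C^\infty$ convergence on products with a torus, strengthening a result of Song and Weinkove. Torus fibrations were treated by Fong and Zhang \cite{FZ}, $C^0$ convergence of the metric by Tosatti, Weinkove and Yang \cite{TWY}, and isotrivial fibrations by Fong and Lee \cite{FL}. Hein, Lee and Tosatti \cite{HLT}, building on \cite{HT}, proved $C^\infty$ convergence away from the singular fibers for every smooth $X$.

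The analytic Minimal Model Program \cite{ST3} needs such a theorem on singular varieties, because minimal models are singular in general. When $n\ge3$ the general fiber can be singular even if $X$ is terminal. Here much less was known. Eyssidieux, Guedj and Zeriahi conjectured convergence of the potentials \cite[Conjecture B]{EGZ2}. They proved it for canonical singularities under the assumption that $\omega_b$ varies smoothly on a Zariski open set, which they verified for $n\le2$. Part (a) needs no such assumption. We know of no earlier estimate for derivatives when the general fiber is singular.

Theorem \ref{main} falls short of the smooth case in one respect: $\Sigma$ depends on $k$ and $U$. We do not prove that a single Zariski open set works for all $k$.

The difficulty is that the metric $\omega_b$ has no known asymptotic model at its singularities, and these singularities vary with $b$. We describe each metric ball of a fiber, at each scale, by an embedding of bounded degree. An algebraic argument then moves all these embeddings coherently to nearby fibers, provided that $b\notin\Sigma$. This yields approximate solutions of arbitrarily high order, which we compare with the flow by the maximum principle.

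We use the RCD theory of Sz\'ekelyhidi \cite{Sz1,Sz2} and Guo-Song-Sturm \cite{GSS}, and the three-annulus and dimension counting arguments of Donaldson-Sun \cite{DS2}. The expansion is modeled on \cite{HT,HLT}, and the final iteration on Savin's improvement of flatness \cite{Sa}. The motion of embeddings is in the spirit of Zariski equisingularity and Mostowski's Lipschitz stratifications.

Section 2 contains the basic estimates and proves (a). Section 3 studies a single fiber, and section 4 the variation of the fibers. Approximate solutions are built in section 5, and convergence is proved in section 6.

\section{Estimates}

Let $\chi$ be a K\"ahler form on $Y$ whose pullback, also written $\chi$, represents $c_1(K_X)$. Let $\Omega$ be an adapted volume form with $dd^c\log\Omega=\chi$. Put
\[
\e=e^{-t},\qquad \omega^v=\omega_0+dd^cv,\qquad \omega[\Psi]=(1-\e)\chi+\e\omega_0+dd^c\Psi .
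\]
Then $\omega(t)=\omega[\varphi]$, where $\varphi$ is bounded on finite time intervals and
\begin{equation}\label{ma}
(\partial_t+1)\varphi=\log\frac{\omega[\varphi]^{m+n}}{\e^n\Omega}\qquad\text{on }X_\reg .
\end{equation}
The operator $\partial_t+1$ annihilates $\e v$ when $v$ is independent of $t$.

Fix a log resolution $X'\to X$, an isomorphism over $X_\reg$, which carries a relatively ample exceptional divisor. Choose a smooth affine Zariski open set $Y^\circ$ over which the resolution is log smooth, the fibers are normal and log terminal with $(X_b)_\reg=X_b\cap X_\reg$, the metric $\omega_\can$ is smooth, and $r_0K_{X/Y}$ has a generator $\Theta$ for some $r_0$. Write $\Omega=\binom{m+n}{m}\Omega_b\wedge\mu$ with $\int_{X_b}\Omega_b=\int_{X_b}\omega_0^n$. Then
\[
\omega_\can=\chi+dd^c\varphi_\infty,\quad \omega_\can^m=e^{\varphi_\infty}\mu,\qquad \omega_b=\omega^{\psi_b}|_{X_b},\quad \omega_b^n=\Omega_b,\quad \sup\psi_b=0 ,
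\]
and $\varphi_\infty$ is continuous on $Y$ \cite[Theorem A]{EGZ2}. Fix a projective embedding of $X$, and sections $\sigma=(\sigma_j)$ of a power of $\cO(1)$ which generate the ideal of the singular locus, with $|\sigma|\le1$. Constants in this section are locally uniform in $b\in Y^\circ$.

\begin{lemma}\label{barrier}
There are $a>0$ and a bounded function $h$, smooth on $X_\reg$, such that $h_\delta=h+\delta\log|\sigma|^2$ satisfies $\omega^{h_\delta}\ge0$ and
\[
(\omega^{h_\delta})^n|_{X_b}\ge c|\sigma|^{-a}\Omega_b
\]
for all small $\delta>0$. Moreover $\int_{X_b}|\sigma|^{-a}\Omega_b\le C$.
\end{lemma}

\begin{proof}
Let $\{s_i=0\}$ be the exceptional divisors. For suitable small $e_i,e,\kappa>0$, the function $g=\sum e_i\log|s_i|^2+e\sum|s_i|^{2\kappa}$ satisfies $\frac12\omega_0+dd^cg\ge\omega'$, where $\omega'$ has cone angle $2\pi\kappa$ along these divisors. Normalize so that $\kappa e^{\kappa g}\le1$ and put $h=e^{\kappa g}$. Then $\omega^{h_\delta}\ge\kappa e^{\kappa g}\omega'$ for small $\delta$. On $X_b'$, the density of $\Omega_b$ is comparable to $\prod|s_i|^{2a_i}$ with $a_i>-1$, and $|\sigma|\ge c\prod|s_i|^C$. Both claims follow for small $\kappa$ and $a$.
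\end{proof}

\begin{lemma}\label{fiber}
The function $\psi_b$ is continuous, $|\psi_b|\le C$, and $C^{-1}\omega_0\le\omega_b\le C|\sigma|^{-C}\omega_0$. Each derivative of $\omega_b$ is bounded by a power of $|\sigma|^{-1}$.
\end{lemma}

\begin{proof}
The bound for $\psi_b$ is in \cite{DGG}. The function $\tr_{\omega_b}\omega_0$ is bounded \cite{CC}. The Chern-Lu inequality, applied to $\log\tr_{\omega_b}\omega_0-A\psi_b+\delta\log|\sigma|^2$, makes the bound uniform. The equation then gives the upper bound for $\omega_b$, and the interior estimates of \cite{ShW} give the derivatives. Since $\Delta\psi_b$ is bounded, continuity follows from Proposition \ref{structure}(a) below.
\end{proof}

We now prove part (a) of the theorem.

\begin{lemma}\label{C0}
We have $|\varphi|\le C$, and $\varphi\to f^*\varphi_\infty$ uniformly over compact subsets of $Y^\circ$.
\end{lemma}

\begin{proof}
Since $\e^{-n}\omega[0]^{m+n}\le C\omega_0^{m+n}\le C\Omega$, the maximum principle for $\varphi+\delta\e\log|\sigma|^2$ bounds $\varphi$ above. At integer times $j$ solve $\omega[u_j]^{m+n}=c_je^{-nj}\Omega$ with $\sup u_j=0$. The $c_j$ are bounded above and below, and $|u_j|\le C$ by \cite{GPTW}. Interpolating the $u_j$ linearly in $\e$ and subtracting a constant gives a bounded subsolution of \eqref{ma}. After mixing it with a small multiple of $\e h_\delta$, the maximum principle bounds $\varphi$ below.

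Let $\underline\varphi(b)$ be the lower limit of $\varphi(x,t)$ as $f(x)\to b$ and $t\to\infty$. Suppose that a smooth $\zeta$ with $\chi+dd^c\zeta>0$ touches $\underline\varphi$ strictly from below at $b_0\in Y^\circ$. Fix $\lambda>0$, and choose $\tau$ with $c\lambda^n\tau^{-a}\ge1$. By Richberg's theorem there is a smooth strictly $\omega_0$-plurisubharmonic function on $X_{b_0}$ equal to $\psi_{b_0}$ on $\{|\sigma|\ge\tau/2\}$. It extends to a smooth function $v$ near $X_{b_0}$ with $\omega^v\ge0$ \cite{De2}. Put $v'=(1-\lambda)v+\lambda h_\delta$. On fibers close to $X_{b_0}$ we have $(\omega^{v'})^n\ge(1-\lambda)^{n+1}\Omega_b$.

For suitable $t_j\to\infty$ and $\delta=\delta_j$, the function $\varphi-\zeta-\e v'+(t-t_j)^2$ has local minima in $X_\reg$ at which $b\to b_0$ and $t-t_j\to0$. Evaluating \eqref{ma} there, and then letting $\lambda\to0$, gives
\[
\underline\varphi(b_0)\ge\log\big((\chi+dd^c\zeta)^m/\mu\big)(b_0).
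\]
Let $\psi_Y\le0$ be $\chi$-plurisubharmonic, smooth on $Y^\circ$, and $-\infty$ on the complement. Apply the inequality at a minimum of $\underline\varphi-(1-\tau)\varphi_\infty-\tau\psi_Y$. The minimum is at least $-C\tau$, so $\underline\varphi\ge\varphi_\infty$ on $Y^\circ$.

Finally let $\nu$ be the probability measure proportional to $e^{\varphi_\infty}\Omega$. Jensen's inequality in \eqref{ma} gives $(\partial_t+1)\int\varphi\,d\nu\le\int\varphi_\infty\,d\nu+o(1)$. With the lower bound, this shows that $\varphi\to\varphi_\infty$ in $L^1$. Hartogs' lemma on $X'$ gives the uniform upper bound.
\end{proof}

\section{Estimates for the metric on a fiber}

Fix $U\Subset Y^\circ$. In this section $F=X_b$ with $b\in\bar U$, and constants are independent of $b$. Distances and the Laplacian are those of $\omega_F=\omega_b$, normalized so that $dd^c|z|^2$ is Euclidean. A \emph{limit} $(Z,p)$ is a pointed Gromov-Hausdorff limit of $(X_{b_j},r_j^{-2}\omega_{b_j},p_j)$ with $r_j\to0$. Holomorphic functions on $Z$ are understood to be continuous, and holomorphic on the regular set. We need the following form of Donaldson-Sun theory.

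\begin{proposition}\label{structure}
\begin{enumerate}[(a)]
\item $F$ is a noncollapsed $RCD(0,2n)$ space, homeomorphic to the variety, and $\Vol B(p,r)\ge cr^{2n}$ for $r\le1$.
\item Convergence to a limit $Z$ is smooth on a connected dense open set $Z_\reg$. If $r_x$ is the harmonic radius, then $\Vol(\{r_x<r\}\cap B(p,1))\le Cr^{5/2}$.
\item For each $A$ there is $\theta>0$ such that for all $p\in F$ and $r\le\theta$ there are $r'\in[\theta r,r]$ and a potential $\phi$ of $\omega_F$ on $B(p,Ar')$ with $|\phi-d(p,\cdot)^2|\le r'^2/A$.
\item There is $\theta_0>0$ such that bounded holomorphic functions on $B(p,R)\subset Z$ separate the points of $B(p,\theta_0R)$. On the smaller ball they are uniform limits of holomorphic functions on the approximating balls.
\item If $Z$ is a cone with vertex $p$, the degrees of its homogeneous holomorphic functions are algebraic numbers.
\end{enumerate}
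\end{proposition}

Part (a) is \cite[Corollary 1.2]{GSS}. The volume bound is uniform by Bishop-Gromov, since Lemma \ref{fiber} provides a ball of definite volume. In particular we have the mean value and Harnack inequalities, and the gradient estimate of \cite{Ji}.

For smooth Einstein manifolds, (b)--(e) are in \cite{DS1,DS2}. The arguments were extended to singular K\"ahler-Einstein RCD spaces in \cite{Sz1,Sz2,HaS}. We recall why they allow the variety to vary. Almost Euclidean balls lie in $F_\reg$ \cite[\S2]{Sz2}. The threshold depends only on $n$ \cite[\S6]{Sz1}: a singular point has an iterated tangent cone $\mathbb R^j\times C(S)$ with $S$ smooth, Einstein and not the unit sphere, and Anderson's gap lemma applies to $S$. This gives smooth convergence on $Z_\reg$. Strata of codimension at most two are excluded by the local arguments of \cite{Sz1,Sz2}, and \cite{ABS} gives the volume bound.

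Given (b), the peak section construction yields (c) and (d). It uses H\"ormander's estimate on the regular part of a Stein neighborhood, as in \cite[\S2]{Sz2}, so $[\omega_0]$ need not be rational. Given (b)--(d), a limit cone is a normal affine variety, and $\Theta$ converges to a parallel pluricanonical form on it. Volume minimization then gives (e), as in \cite[\S2.3 and Appendix]{DS2}; see also \cite{HaS}.

Call $(p,r)$ \emph{$\delta$-conical} if $r\le\delta^2$ and the volume ratios at radii $\delta r$ and $r/\delta$ differ by at most $\delta$. As $\delta\to0$ such balls converge to cones. For each $p$, at most $C(\delta)$ dyadic scales fail to be $\delta$-conical.

The next lemma is due to Hein-Sun and Chiu \cite{Ch} for limits of smooth manifolds.

\begin{lemma}\label{subq}
On a limit cone, a homogeneous harmonic function $u$ of degree $0<\lambda<2$ is the real part of a holomorphic function.
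\end{lemma}

\begin{proof}
We may assume $n\ge2$. The function $g=d^cu(r\partial_r)$ is harmonic of degree $\lambda$. So $\beta=d^cu-dg/\lambda$ is a coclosed harmonic form with $\beta(\partial_r)=0$, and $|\beta|$ is locally bounded and homogeneous of degree $\lambda-1$. The cutoff functions given by (b) justify integration by parts. For a radial test function $\varrho\ge0$,
\[
\int\varrho|\nabla\beta|^2=(1-\lambda)\int\frac{\varrho'}r|\beta|^2,\qquad
\int\varrho\,\nabla_i\beta_j\nabla_j\beta_i=\int\frac{\varrho'}r|\beta|^2 .
\]
The sum of the left sides is nonnegative, while $\int\varrho'r^{-1}|\beta|^2<0$ unless $\beta=0$. Hence $d^cu=dg/\lambda$ is exact.
\end{proof}

Let $x_p$ be the linear form whose Fubini-Study norm attains its maximum $1$ at $p$. A \emph{polynomial of degree $D$ at $p$} is a function $s/x_p^D$ with $s\in H^0(F,\cO(D))$. We show that one degree suffices at all points and scales.

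\begin{lemma}\label{poly}
There is $D$ such that $V=H^0(F,\cO(D))$ has the following properties.
\begin{enumerate}[(a)]
\item If $R$ is small, $r\le R$, and $g$ is holomorphic on $B(p,R)$ with $|g|\le1$, then there is a polynomial $P$ of degree $D$ with $|g-P|\le C(r/R)^4$ on $B(p,r)$.
\item For $x\ne p$ there is $s\in V$ with $s(p)=0$ and $|s(x)|\ge c\sup_{B(p,d(p,x))}|s|>0$.
\item $\sup_{B(p,2r)}|s|\le C\sup_{B(p,r)}|s|$ for all $s\in V$ and $r>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $(p,r)$ \emph{$D$-admissible} if there is a tuple $y$ of at most $D$ polynomials of degree $D$ with $|y|\le1$ on $B(p,r/D)$ and $|y|\ge5$ on $\partial B(p,r')$ for some $r'\le r$.

\emph{Step 1.} Suppose that $(p,r)$ is $D$-admissible and $g$ is holomorphic on $B(p,r)$ with $|g|\le1$. Let $\vartheta$ be a cutoff function of $|y|$ on $B(p,r')$, equal to $1$ for $|y|\le2$ and to $0$ for $|y|\ge3$. The norm of $\bar\partial\vartheta$ with respect to $dd^c\log(1+|y|^2)$ is bounded, and $K_F$ is flat. Demailly's $L^2$ estimate \cite{De1} and normality give a polynomial $P$ of degree $AD$ with
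\[
\int_F|P-\vartheta g|^2(1+|y|^2)^{-A}\,\Omega_b\le C5^{-A}r^{2n}.
\]
So for every $\tau>0$, $g$ is within $\tau$ of a polynomial of degree $D'(D,\tau)$ on $B(p,r/2D)$. By Proposition \ref{structure}(d) and compactness, it follows that $(p,r/2)$ is $D''(D)$-admissible when $r$ is small.

\emph{Step 2.} Each fixed small $r$ is admissible, uniformly in $p$ and $b$. Linear forms will do, once we know that points which are close in projective space are uniformly close for $d$.

To see this, let $b_j\to b$, and let $p_j,p_j'\in X_{b_j}$ have the same limit. By the volume bound, these points lie within distance $\delta$ of a fixed compact subset of $X_\reg$. On such sets $\omega_{b_j}\to\omega_b$ smoothly, by Lemma \ref{fiber} and uniqueness. Since $(X_b,d)$ is homeomorphic to $X_b$, letting $\delta\to0$ gives $d(p_j,p_j')\to0$.

\emph{Step 3.} By Proposition \ref{structure}(d), compactness and homogeneous expansion, there is $\ell$ such that on every limit cone the homogeneous holomorphic functions with degrees in $(0,\ell)$ vanish simultaneously only at the vertex. Take $\ell$ transcendental. Let $\|\cdot\|_r$ be the averaged $L^2$ norm on $B(p,r)$. Let $\nu(r)$ be the largest dimension of a space of holomorphic functions on $B(p,2r)$ on which $\|g\|_{2r}\le2^\ell\|g\|_r$. We claim that there are $\delta$ and $D_0$ such that at a $\delta$-conical scale:
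\begin{enumerate}[(i)]
\item $\|g\|_{2r}\le2^{\ell+\delta}\|g\|_r$ implies $\|g\|_r\le2^{\ell-\delta}\|g\|_{r/2}$;
\item $\nu(r)=\nu(r/2)$;
\item any space realizing $\nu(r)$ contains a tuple $y$ satisfying the inequalities for $D_0$-admissibility.
\end{enumerate}
Otherwise pass to a limit cone. A failure of (i) gives, by log-convexity, a homogeneous holomorphic function of degree $\ell$. This contradicts (e). The limit of a space as in the definition of $\nu$ projects injectively to the functions of degree less than $\ell$, and these functions lift by (d). Hence both numbers in (ii) equal the dimension of that space of functions, and the projection is bijective. So every homogeneous function of degree less than $\ell$ is the leading term of an element of the limit space. Rescaling toward the vertex gives (iii).

Now consider a run of consecutive $\delta$-conical dyadic scales whose top scale $R$ is $D$-admissible. Take a space realizing $\nu(R)$. By (i) and Step 1, at a scale comparable to $R/D$ we can replace it by a space of polynomials of degree $D'(D)$ which satisfies the same inequality. By (i) and (ii), this space realizes $\nu$ throughout the rest of the run. By (iii), all these scales are admissible with a constant depending only on $D$.

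The number of runs and of remaining scales is bounded. Steps 1 and 2 therefore show that all small scales are $D_1$-admissible for one $D_1$.

\emph{Step 4.} Apply Step 1 with $\tau=(2D_1)^{-4}$ and iterate on the remainder. This gives (a). Part (b) follows from Step 1 and Proposition \ref{structure}(d) at small distances, and from Step 2 at large ones.

In (c) we may assume that $r$ is small. Let $P=s/x_p^D$ with $\sup_{B(p,r)}|P|=1$, and put $u=\log(1+|P|^2)$. Take an admissible tuple with $|y|\le1$ on $B(p,8r)$ and $|y|\ge5$ on $\partial B(p,r')$, where $r'\le Cr$. By Proposition \ref{structure}(c), $r^{-2}\omega_F$ has a uniformly bounded potential $\phi$ on $B(p,r')$. For a large fixed $A$, the function $\max\{\phi,A\log\frac{1+|y|^2}4\}$ equals $\phi$ on $B(p,8r)$ and extends to a plurisubharmonic weight on $\cO(AD_1)$. Comparing with the intersection number gives
\[
\int_{B(p,8r)}dd^cu\wedge\omega_F^{n-1}\le Cr^{2n-2}.
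\]
Thus $u$ is a harmonic function $H\ge u\ge0$ minus a Green potential of bounded average. Harnack's inequality bounds $H$, and hence $u$, on $B(p,2r)$.
\end{proof}

For small $r$, a \emph{frame} $B$ at $(p,r)$ is a basis $s_0=x_p^D,s_1,\dots,s_N$ of $V$, with $s_i(p)=0$ for $i\ge1$, whose Hermitian norm $\|\cdot\|_B$ is uniformly comparable to $\sup_{B(p,r)}|\cdot|$. Its coordinates are $y_i=s_i/s_0$. By Lemma \ref{poly}(b) we can scale the $s_i$ so that
\[
B(p,cr)\subset F\cap\{|y|\le1\},\qquad F\cap\{|y|\le10\}\subset B(p,r).
\]
Let $y'$ be a frame at $(p',r')$ with $r\le r'$ and $d(p,p')\le Cr'$. The gradient estimate and Lemma \ref{poly}(c) give
\begin{equation}\label{trans}
y'=y'(p)+\frac{Ty}{1+\mathbf a\cdot y},\qquad |y'(p)|\le C,\quad |T|\le C\frac r{r'},\quad |\mathbf a|\le Cr .
\end{equation}
They also show that $\|\cdot\|_B$ and $\|\cdot\|_{B'}$ agree up to a factor $C(r'/r)^C$, and that the coefficients of a real affine function of $y$ are controlled by its supremum on $B(p,cr)$.

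\begin{lemma}\label{camp}
\begin{enumerate}[(a)]
\item Let $\alpha<2$ and $|u|+|\Delta u|\le1$ on $F$. In each frame there is a real affine function $l(y)$, depending linearly on $u$, with $|u-l|\le C_\alpha r^\alpha$ on $B(p,r)$.
\item Let $\Phi_0$ be a smooth local potential of $\omega_0$. For $p\in F$ and small $\rho$ there are a frame at $(p,r)$, with $c\rho\le r\le\rho$, and a real affine $l(y)$, such that $\Phi_0+\psi_b-l$ vanishes at $p$, is $O(\rho^2)$ on $B(p,r)$, and is at least $c\rho^2$ on $F\cap\{\frac12\le|y|\le2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E(r)$ be the uniform distance on $B(p,r)$ from $u$ to the real parts of polynomials of degree $D$. Given $\theta$, at a sufficiently conical scale we have
\[
E(\theta r)\le C\theta^2E(r)+C_\theta r^2,
\]
with $C$ independent of $\theta$. Indeed, a normalized counterexample converges to a harmonic function on a cone. By Lemma \ref{subq}, this function is within $C\theta^2$ of the real part of a holomorphic function on $B(p,\theta)$. We lift that function and apply Lemma \ref{poly}(a). At the boundedly many other scales we use $E(\theta r)\le E(r)$. Iteration gives (a), with $l$ the $L^2$ projection of $u$.

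If $u$ is pluriharmonic on $B(p,R)$, then so are all the homogeneous components of the limit. The same argument gives $E(\theta r)\le C\theta^4E(r)$, and so $E(r)\le C(r/R)^3\sup|u|$.

For (b), take $r$ and $\phi$ from Proposition \ref{structure}(c) with $A$ large. Potentials of size $CR^2$ exist on all small balls $B(p,R)$. Hence $\Phi_0+\psi_b-\phi$ is a sum of pluriharmonic functions of size $CR^2$ on the balls of radii $R=2^iAr$. On $B(p,r)$ it therefore differs from an affine function by at most $\sum_i Cr^3/(2^iAr)\le Cr^2/A$. Since $d(p,\cdot)\ge cr$ where $|y|\ge\frac12$, a large $A$ gives (b).
\end{proof}

Let $\Ch$ be the Chow form of $F\subset\mathbb P(V^*)$. For $w\in\operatorname{End}V$ put $e_B(w)=\|w\cdot\Ch\|_B/\|\Ch\|_B$. This measures the failure of $w$ to be tangent to $F$. The exponent $1+\gamma$ in the next lemma is what prevents errors from accumulating over many scales.

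\begin{lemma}\label{vector}
Let $B$ and $P$ be frames at $(p,r)$ and $(p',R)$, with $r\le R$ and $d(p,p')\le CR$. For every $\gamma\in(0,1)$,
\[
\|w\|_B\le C_\gamma(R/r)^{1+\gamma}\|w\|_P+C_\gamma(R/r)^{C}e_P(w),
\]
where the exponent $C$ does not depend on $\gamma$.
\end{lemma}

\begin{proof}
Use the operator norms $\|w\|_r$ defined by the supremum on $B(p,r)$. We claim that there is $\delta>0$ with the following property. If $r\le\delta$ and $e(w)\le\delta\|w\|_r$ at scale $r$, then $\|w\|_{\theta r}\le\theta^{-1-\gamma}\|w\|_r$ for some $\theta\in[\delta,\frac12]$. The lemma follows by iterating from the last scale at which the hypothesis fails, because $e(w)$ changes by at most $C(R/r)^C$ between scales.

If the claim is false, pass to a limit $Z$. By Lemma \ref{poly}(c), $V$ converges to a space of holomorphic functions of the same dimension. We obtain a map $y:Z\to\C^N$ and an endomorphism $w$ annihilating the limiting Chow form. The projective vector field of $w$ is then tangent to every component of the limit cycle.

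Apply Lemma \ref{poly}(a) to local coordinates on $B(x,cr_x)$, and then Lemma \ref{poly}(c). This shows that $|dy(v)|\ge cr_x^C|v|$ on $Z_\reg\cap B(p,2)$. So the vector field lifts to a holomorphic field $\xi$ there, with $|\xi|\le Cr_x^{-C}$. Since $Z_\reg$ is Ricci-flat, $\log^+|\xi|$ is subharmonic on it. Take cutoffs at $r_x\approx r$ with Laplacian $O(r^{-2})$. By Proposition \ref{structure}(b) they produce an error $O(r^{1/2}\log r)$. Hence $\log^+|\xi|$ is subharmonic across the singular set, and $\xi$ is bounded near $p$.

Now $w(g)=\xi(g)+w(1)g$ for $g$ in the limit of $V$. The gradient estimate and Lemma \ref{poly}(c) give $\|w\|_\theta\le C/\theta$. This is a contradiction for small $\theta$.
\end{proof}

\section{Higher order estimates for the family of fibers}

We now move frames to nearby fibers. Shrink $Y^\circ$ to an affine set $Y_1$ over which the spaces $H^0(X_b,\cO(D))$, and the finitely many similar spaces used below, are trivialized. A basis of $V$ is then a matrix $g\in GL_{N+1}$. All our algebraic data are defined over a countable algebraically closed field $\Bbbk\subset\C$.

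Let $\A=\C[\beta_1,\dots,\beta_m]/(\beta)^{q+1}$. A jet $\sum x_\alpha\beta^\alpha\in\A$ is \emph{$C$-steady} if $|x_\alpha|\le C|x_0|$ for all $\alpha$, and \emph{steady} if $C=1$. Rescaling $\beta$ turns $C$-steady jets into steady ones. For a finite set $\cQ\subset\Bbbk[Y_1\times GL_{N+1}]$, an $\A$-valued point $(b,g)$ is \emph{$\cQ$-steady} if $Q(b,g)$ is steady for all $Q\in\cQ$.

\begin{lemma}\label{select}
Given $\cQ$ and $\nu$, there are a finite set $\cQ'$ and a constant $C$ with the following property. Let $(b,g_1),\dots,(b,g_\nu)$ be $\cQ'$-steady. Let $g\in GL_{N+1}(\C)$, and let $t_i\ge0$ with $\sum t_i=1$. Then there are jets $g^1,\dots,g^\nu,g^*$ with constant term $g$ such that:
\begin{enumerate}[(a)]
\item $Q(b,g^*)$ is $C$-steady for all $Q\in\cQ$;
\item the entries of $g_i(g^i)^{-1}$ are $C$-steady;
\item the jets $c^i=g^i(g^1)^{-1}$ and $c^*=g^*(g^1)^{-1}$ satisfy
\[
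\Big|c^*_\alpha-\sum t_ic^i_\alpha\Big|\le C\Big(1+\max_{i,\,|\alpha'|<|\alpha|}|c^i_{\alpha'}|\Big)^{|\alpha|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose not. Take counterexamples with $C=j$ and with sets $\cQ'_j$ exhausting the countable ring. They define points over a nonprincipal ultrapower $\K$ of $\C$. This is an algebraically closed valued field. Its valuation ring $O$ consists of the bounded elements, and its residue characteristic is zero. Below, $|\cdot|$ denotes the valuation, and $\beta$ is nilpotent as in $\A$.

Call a $\Bbbk$-homomorphism $\tau$ from a subfield of $\K$ to $\K[\beta]$ steady if $\tau(x)\in x(1+(\beta)O[\beta])$ for all $x$. Each $(b,g_i)$ defines a steady $\tau_i$ on the field generated by its constant terms. We claim that a steady $\tau$ on a countable field $K_1$ extends steadily to any larger countable subfield.

The extension to the algebraic closure of $K_1$ is unique. It maps the strict henselization of $O\cap K_1$ into $O[\beta]$, by formal \'etaleness. So it is steady on the units of that ring, and therefore on its fraction field. In residue characteristic zero, every further finite extension has a basis of radicals whose values are distinct modulo the value group. A radical of a steady element is steady. So is a sum of steady elements with distinct values. This handles algebraic extensions.

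Next let $K_1$ be algebraically closed and $x\notin K_1$. For each $\alpha$, the balls
\[
\{z:|z-\tau_\alpha(x')|\le|x-x'|\},\qquad x'\in K_1,
\]
meet pairwise, because $|\tau_\alpha(x'-x'')|\le|x'-x''|$. They form a countable chain, so they have a common point by the saturation of $\K$. Take this point as $\tau_\alpha(x)$. Then each $x-x'$ is steady, and so is each element of $K_1(x)$. This proves the claim.

By repeated extension we find a countable field $K'$, containing $g$ and the $t_i$, such that every $\tau_i$ is a steady automorphism of $K'[\beta]$ fixing $\beta$. The logarithms $\mathcal D_i=\log(\tau_1^{-1}\tau_i)$ are derivations which kill the coordinates of the base point. Their coefficients do not increase the valuation $|\cdot|$. Put
\[
\tau_*=\tau_1\exp\Big(\sum t_i\mathcal D_i\Big),\qquad g^i=\tau_i(g),\qquad g^*=\tau_*(g).
\]
Then $\tau_*$ is steady and agrees with $\tau_1$ on the base point. This gives (a) and (b) in $\K$.

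For a derivation $\mathcal D$ put $A=\mathcal D(g)g^{-1}$, which is linear in $\mathcal D$. We have $\exp(\mathcal D)(g)g^{-1}=1+A+\frac12(\mathcal DA+A^2)+\cdots$. The coefficient of $\beta^\alpha$ is $A_\alpha$ plus products of derivatives of lower coefficients, of total order at most $|\alpha|$. Applying $\tau_1$ adds terms of the same kind. Induction on $|\alpha|$ gives (c) in $\K$.

Thus (a)--(c) hold with one constant for almost all $j$, a contradiction.
\end{proof}

Fix a small $\eta>0$ and an integer $L\ge1/\eta$. For small $\rho$ put $\Lambda=\rho^{-1/L}$ and $r_j=\Lambda^{-j}$, so that $r_L=\rho$. From now on
\[
A\lesssim A'\qquad\text{means}\qquad A\le C\rho^{-C'\eta}A',\quad\text{with }C'\text{ independent of }\eta\text{ and }L.
\]
Let $F=X_{b_0}$, and use local coordinates $b$ centered at $b_0$. For each \emph{level} $j=1,\dots,L+1$ choose frames of scale $r_j$ whose sets $\{|y|\le1\}$ cover $F$ and whose balls have bounded overlap. Let $\vartheta_B$ be a partition of unity for each level, supported in $\{|y_B|\le2\}$ and built from cutoff functions of the $y_B$. Frames of levels $j\le j'$ are \emph{near} if their centers are within $10r_j$.

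\begin{proposition}\label{move}
There is $\iota\in(0,1]$ with the following property. For each $\eta$ there are $L$ and a proper algebraic set $\Sigma\subset Y$ such that, for $b_0$ in a compact subset of $U\setminus\Sigma$ and small $\rho$, the frames extend holomorphically to $|b|\le\rho^\eta$ and satisfy:
\begin{enumerate}[(a)]
\item If $P$ and $B$ are near and $r_B\le r_P$, then on $\{|y_B|\le10\}$ the function $y_P(y_B,b)$ is bounded, and $|\partial_y^iy_P|\le C(r_B/r_P)^i$ for $i\ge1$. The same holds for fixed affine coordinates, with $r_P=1$. If the levels differ by at most one, the inverse map has derivatives $\lesssim1$.
\item Each $x\in X_b$ has a \emph{shadow} $x'\in F$, such that $|y_B(x)-y_B(x')|\lesssim|b|^\iota$ in every frame in which one of the two has norm at most $5$.
\item On the set $\{|y|\le5\}$ of a frame of level $L$, we have $(\rho^2dd^c|y|^2)^n|_{X_b}\le C\Omega_b$. The function $|\sigma|+\rho^{1/2}$ varies by a bounded factor on this set, over all $b$.
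\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: choice of jets.} Let $\cQ_{L+1}$ consist of the entries of $g$ and $g^{-1}$ and the coefficients of two Chow forms. The first is that of $X_b$ in the basis $g=(s_i)$. The second is that of its image under the sections $s_it_j$. Here $(t_j)$ consists of the monomials of degree $r_0(n+1)$ in the $s_i$, the sections $(s_0^{n+1}dy_{i_1}\wedge\dots\wedge dy_{i_n})^{r_0}/\Theta$, and generators $\sigma_j$ of the same degree. We increase $r_0$ if necessary.

Define $\cQ_{j-1}=\cQ_j\cup\cQ_j'$ by Lemma \ref{select}, with $\nu$ the overlap bound. Let $\Sigma$ be the union of $Y\setminus Y_1$ and the zero sets of those functions $Q(\cdot,\mathrm{Id})$, $Q\in\cQ_0$, which are not identically zero. Regard the fixed basis as the only frame of level $0$. For $b_0\notin\Sigma$ and small $\delta$, the jet $(b_0+\delta\beta,\mathrm{Id})$ is $\cQ_0$-steady.

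Now proceed level by level. Given a frame $B$ with center $p_B$, apply Lemma \ref{select} to its \emph{parents}, the frames $P$ of the previous level with weight $t_P=\vartheta_P(p_B)>0$. Give $B$ the jet $g^*$. Rescale $\beta$ by a constant after each level.

\emph{Step 2: compatibility.} Let $m_B\in GL(V\otimes\A)$ carry the frame $B$ to its jet. Let $M_\alpha(j)$ be the largest value of $\|(m_B^{-1}m_{B'})_\alpha\|_B$ over frames of level $j$ with centers within $100r_j$. Then $M_\alpha(1)\le C\Lambda^C$. Write $O_\alpha$ for any term bounded by
\[
C\Lambda^C\Big(1+\max_{|\alpha'|<|\alpha|}M_{\alpha'}(j-1)\Big)^C,
\]
with exponents depending on $q$ but not on $L$.

Let $B,B'$ be such a pair, and let $P_1$ be a parent of $B$. For a parent $P$ of $B$ or $B'$ put $w_P=(m_{P_1}^{-1}m_P)_\alpha$. By parts (b) and (c) of Lemma \ref{select},
\[
(m_{P_1}^{-1}m_B)_\alpha=\sum_P\vartheta_P(p_B)w_P+O_\alpha .
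\]
The same formula holds for $B'$, since $\sum\vartheta_P=1$ and a change of the reference parent alters all the $w_P$ by a common term, up to $O_\alpha$. Therefore
\[
(m_B^{-1}m_{B'})_\alpha=\sum_P\big(\vartheta_P(p_{B'})-\vartheta_P(p_B)\big)w_P+O_\alpha .
\]
The differences of the weights are $O(\Lambda^{-1})$. The Chow form is steady in both $P_1$ and $P$. Comparing the coefficients of $\beta^\alpha$ in these two Chow forms gives $e_{P_1}(w_P)=O_\alpha$. Lemma \ref{vector} with $\gamma=1/L$ now yields
\[
M_\alpha(j)\le C\Lambda^{1/L}M_\alpha(j-1)+O_\alpha .
\]
By induction on $|\alpha|$, $M_\alpha(j)\le C\Lambda^{C(q)}$ at all levels, with $C(q)$ independent of $L$. The same bound follows for $m_P^{-1}m_B$ when $P$ is a parent of $B$.

\emph{Step 3: actual motions.} Replace each jet by its polynomial representative in $b$. The entries of $g^{\pm1}$ are steady and bounded by a fixed power of $\rho^{-1}$. So the estimates for transition matrices and Chow forms persist up to a relative error $C\rho^{-C_0}|b|^{q+1}$, where $C_0$ is independent of $q$ and $L$. Choose $q$ with $\eta q\ge C_0+1$. Then choose $L$ so large that all the powers of $\Lambda$ which occur are smaller than $\rho^{-\iota\eta/10}$, where $\iota$ is specified below.

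For $|b|\le\rho^\eta$, each transition between parent and child, or between near frames of one level, is now its value at $b=0$ composed with a projective map close to the identity. Composing these along a chain of parents and using \eqref{trans} gives (a) for $i=1$. The ratio of the denominators of two near frames is a smooth function of the fixed coordinates, since the entries of $g$ are steady. Its oscillation on $\{|y_B|\le10\}$ is therefore $O(r_B)$. As the transition is projective, this gives (a) for $i\ge2$.

In each frame the Chow forms of $X_b$ and $F$ have relative distance $O(|b|)$. By the \L ojasiewicz inequality on the Chow variety, the two cycles are within Hausdorff distance $C|b|^\iota$, with $\iota$ depending only on the degree and the dimensions.

We prove (b) by induction on the level. A shadow for level $j$ is accurate in the frames of level $j+1$ up to a factor $\Lambda^C$. Hence $x$ lies in $\{|y_B|\le2\}$ for some $B$ of level $j+1$, and all frames containing $x$ are near $B$. Choose the new shadow by Hausdorff closeness in $B$. By (a) it serves for all these frames.

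Finally, steadiness of each coefficient of a Chow form is preserved by diagonal rescaling. In the second Chow form, multiply the Jacobian sections by $\rho^{nr_0}$, and divide the $\sigma_j$ by $|\sigma(p_B)|+\rho^{1/2}$. On $F\cap\{|y|\le10\}$ the rescaled functions are bounded, by the gradient estimate, and the rescaled $\sigma$ is almost constant. Hausdorff closeness of the two Segre images transfers these facts to $X_b$. This is (c).
\end{proof}

By Lemma \ref{fiber} there is $c_0\in(0,\frac14)$ such that $\omega_F$ is almost constant at scale $\rho$, with all derivatives, wherever $|\sigma|\ge\rho^{2c_0}$. In a frame of level $L$ centered at such a point, there are coordinates $z=(z_1,\dots,z_n)$, with $z/\rho$ linear in $y$, in which $\omega_F$ is almost Euclidean. The nearby cycles $X_b$ are local graphs of degree one over these coordinates. Hence $(z,b)$ are coordinates on $X$, and $y$ is a bounded holomorphic function of $(z/\rho,b)$.

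Call a point of $X$ \emph{good} if $|\sigma|\ge\rho^{c_0}$. By (c), these charts cover the good points.

\section{Approximate solutions}

A function $v$ on $X\cap\{|b|\le\frac12\rho^\eta\}$ is \emph{tame} if in each frame of level $L$ it is the restriction of a smooth function on $\{|y|\le5\}$ with
\[
|\partial_b^i\partial_y^jv|\lesssim\rho^{\min(j,2)} .
\]
These are real derivatives, and only boundedly many will be used. Fixed smooth functions are tame, by Proposition \ref{move}(a). On the good set, the complex Hessian of a tame function in the coordinates $(z,b)$ is $\lesssim1$, and so are its derivatives under $\rho\partial_z$ and $\partial_b$.

\begin{lemma}\label{extend}
Let $A\ge1$ be a constant. Let $u$ be a function on $F$ with $|u|+|\Delta u|\lesssim1$, and with $|\nabla^j\Delta u|\lesssim\rho^{-j}$ on $\{|\sigma|\ge A\rho^{2c_0}\}$. There is a tame function $\tilde u$, linear in $u$, which equals $u$ on $F\cap\{|\sigma|\ge2A\rho^{2c_0}\}$. If $|u|+|\Delta u|\le C$, then $|\tilde u-u|=o(\rho^2)$ on $F$.
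\end{lemma}

\begin{proof}
Take $l_B$ from Lemma \ref{camp}(a) with $\alpha=2-1/4L$. Put $u_0=0$ and $u_j=\sum\vartheta_Bl_B$, summing over level $j$. Then $u_j-u_{j-1}$ is the sum of the terms $\vartheta_B(l_B-u_{j-1})$.

For overlapping frames $B$ and $P$ of levels $j$ and $j-1$, we have $|l_B-l_P|\lesssim r_j^2$ on $F\cap\{|y_B|\le10\}$. The gradient estimate bounds the linear part of $l_P$ by $\lesssim r_{j-1}$. So by \eqref{trans}, $l_P$ is affine in $y_B$ up to a smooth error $\lesssim r_j^2$. Hence each term is the restriction to $F$ of a function $g_B(y_B)$, supported in $\{|y_B|\le3\}$, with all derivatives $\lesssim r_j^2$.

Next, $|u-u_{L+1}|\le C\Lambda^{-1}\rho^2\sup(|u|+|\Delta u|)$. For the frames of level $L+1$ centered in $\{|\sigma|\ge\frac32A\rho^{2c_0}\}$, interior estimates show that $\vartheta_B(u-u_{L+1})$ has the same form.

Let $\tilde u$ be the sum of all these $g_B$, evaluated at the moved coordinates $y_B(x,b)$. By Proposition \ref{move}(b), only boundedly many terms are nonzero at a point, and their frames are near each other. Part (a) of that proposition and the Cauchy estimates in $b$ show that $\tilde u$ is tame.
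\end{proof}

We now fix the parameters. Put $K=2k+12$. Let $t_0$ be large, and set $s=t-t_0$ and $\e_0=e^{-t_0}$. For small $R\ge\e_0^{1/4}$ put
\[
Q_R=\{|b|\le R,\ |s|\le R^2\},\qquad \rho=\max\big(R,\e_0^{1/(2K+2)}\big)^M,\qquad\lambda=\rho^{ac_0/2n}.
\]
Then $R\le\rho^{1/M}\le R^{2/(K+1)}$. Choose $M$ so large that $\lambda+\rho^{1/2}\le R^{2K}$. Then choose $\eta$ so small that each of the finitely many bounds $\lesssim1$ below is at most $R^{-\iota/100}$. This determines $\Sigma$. The point $b_0$ ranges over a compact subset of $U\setminus\Sigma$, and $o(1)$ refers to $R\to0$.

Give $b,\bar b$ weight $1$, $s$ weight $2$, and $\e$ weight $3$. A \emph{base polynomial} is a real polynomial $u(b,s)$ of weight at most $K$ such that
\[
\cR_0=(\partial_s+1)u-\log\big((\chi+dd^cu)^m/\mu\big)
\]
has no Taylor terms of weight less than $K-1$. It is determined by $u(b,0)$. The Taylor polynomial $u_*$ of $\varphi_\infty$ is an example. We consider only base polynomials in a small fixed neighborhood of $u_*$. Write $\psi=\psi_{b_0}$.

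\begin{lemma}\label{model}
To each base polynomial $u$ one can attach $\Psi=u+\e v$, where $v-\tilde\psi$ is a finite sum of nonconstant monomials in $b,\bar b,s,\e$ times tame functions, so that:
\begin{enumerate}[(a)]
\item At good points over $Q_{2R}$ we have $\omega[\Psi]=(1+o(1))(\chi+dd^cu+\e\omega_F)$, and the error $\cR$ of $\Psi$ in \eqref{ma} satisfies $|\cR|\le CR^{K-1}$.
\item If the coefficients of weight $j$ in $u'-u$ are $O(ER^{-j})$, then for the same $\rho$ we have $|v'-v|\lesssim E$ over $Q_R$.
\item In fixed coordinates $(z,b)$ near a compact subset of $F_\reg$, let $\hat v$ be the Taylor polynomial of $v$ in $(b,s,\e)$ of weight $K$. Its coefficients have all derivatives $\lesssim1$, and $|v-\hat v|\lesssim R^{K+1}$. The error of $u+\e\hat v$ is $O(R^{K-1})$, together with its derivatives under $\partial_z$, $R\partial_b$ and $R^2\partial_t$.
\end{enumerate}
\end{lemma}

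\begin{proof}
Let $H$ be the Schur complement of the fiber block in $\omega^v$. Then $\cR=\cR_0+\cR_1$, where
\[
\cR_1=-\log\frac{(\omega^v)^n|_{X_b}}{\Omega_b}+\e\,\partial_tv-\log\frac{(\chi+dd^cu+\e(H-\chi))^m}{(\chi+dd^cu)^m}.
\]
Treat $\e$ as an independent variable, with $\partial_t=\partial_s-\e\partial_\e$. In the charts $(z,b)$, $\cR_1$ has derivatives $\lesssim1$ under $\rho\partial_z,\partial_b,\partial_s,\partial_\e$. For the density of $\Omega_b$, this follows from Proposition \ref{move}(c) and the Cauchy estimates.

Start with $v=\tilde\psi$. Suppose that, along $F\cap\{|\sigma|\ge A\rho^{2c_0}\}$, the function $\cR_1$ is a polynomial $\Gamma(b,\bar b)$ plus terms of weight at least $j$. This holds for $j=1$. The terms of weight $j$ have the form $\mathsf m\,g$, with $\mathsf m$ a monomial and $g$ a function on $F$ independent of the chart.

Cut $g$ off near the singular set, let $\bar g$ be its mean, and solve $\Delta w=g-\bar g$ with mean zero. Adding $\mathsf m\tilde w$ to $v$ changes $\cR_1$ by $-\mathsf m(g-\bar g)$ plus terms of higher weight, after increasing $A$. It remains to treat $\mathsf m\bar g$.

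If $\mathsf m$ involves only $b$ and $\bar b$, put this term into $\Gamma$. If $\mathsf m=\e\mathsf m'$, add to $v$ a polynomial $\mathsf p(b,s,\e)$ of weight $j-1$ with $(\partial_s-\Delta_u)\mathsf p=-\bar g\mathsf m'$. Here $\Delta_u$ is the constant coefficient Laplacian of $(\chi+dd^cu)(0)$. This cancels the term up to higher weight. No other monomials occur, because at $\e=0$ the fiber Hessian of $v$ is independent of $s$.

After $K$ steps, $|\cR_1-\Gamma|\lesssim R^{K+1}$ on the good set. To bound $\Gamma$, put $s=\e=0$ and use $\int_{X_b}(\omega^v)^n=\int_{X_b}\Omega_b$. By Proposition \ref{move}(c) and Lemma \ref{barrier}, the points which are not good contribute $\lesssim\rho^{ac_0}$ to each side. Hence $|\Gamma|\lesssim R^{K+1}$ for $|b|\le2R$. The formula for $\omega[\Psi]$ follows from tameness, and (a) is proved.

The construction consists of finitely many linear and polynomial operations, with coefficients depending smoothly on $u$. The terms of weight $j$ in $v$ depend only on the coefficients of $u$ of weight at most $j$. Such monomials are $O(R^j)$ on $Q_R$. This gives (b).

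For (c), argue by induction on the weight. The expansion of $\cR_1$ expresses $\Delta$ of each Taylor coefficient of $v$ through derivatives of coefficients of lower weight. The fixed coordinates have $b$-derivatives $\lesssim1$ in the moving charts. So by the chain rule, this coefficient differs from the corresponding one in a moving chart by derivatives of lower coefficients. It is therefore $\lesssim1$, and interior estimates bound its derivatives. Taylor's theorem in the moving charts bounds $v-\hat v$. Taylor's theorem in the fixed chart bounds the error of $u+\e\hat v$.
\end{proof}

By the Cauchy estimates for the change of coordinates, the formula for $\omega[\Psi]$ in (a) also holds in fixed coordinates near compact subsets of $F_\reg$. We write $\Delta_\Psi$ for the Laplacian of $\omega[\Psi]$.

\section{Convergence}

We first show that the maximum principle never sees the singular set. Put $E=R^{K+1/2}$ and
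\[
\varphi^+=(1-\lambda)\varphi+\lambda\e h_\delta-\Psi,\qquad
\varphi^-=\varphi-(1-\lambda)\Psi-\lambda\e h_\delta .
\]
Then $\varphi^\pm\to\mp\infty$ at the singular set, and $\pm(\varphi^\pm-(\varphi-\Psi))\le C\lambda$. For small $\delta$, both functions equal $\varphi-\Psi+O(\lambda)$ on the good set and at any prescribed finite set of regular points.

\begin{lemma}\label{touch}
Let $\zeta$ be tame. The following hold over $Q_R$.
\begin{enumerate}[(a)]
\item If $|\kappa|\le CR^{-1}$, the maximum of $\varphi^+-\kappa\e\zeta$ on a fiber is attained only at good points.
\item Let $0\le\kappa\le CR$, and let $\zeta_0(b,t)$ satisfy $|\partial_t\zeta_0|+|D^2_b\zeta_0|\le CR$. Suppose that $\varphi^--\zeta_0-\kappa\e_0\zeta$ attains its minimum over $\{|b-b_*|\le\rho^{1/2},\ t_*-\rho\le t\le t_*\}$ at $(x_*,t_*)$, where $f(x_*)=b_*$. Then $x_*$ is good.
\item If $|\varphi-\Psi|\le E$, then at good points $\omega(t)\ge(1-\lambda)\omega[\Psi]+dd^c\varphi^-$, and
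\[
\partial_t\varphi^+\le(1-\lambda)\Delta_\Psi\varphi^++o(E/R^2),\qquad
\partial_t\varphi^-=\log\frac{\omega(t)^{m+n}}{\omega[\Psi]^{m+n}}+o(E/R^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At a maximum, on the fiber, $\lambda\omega^{h_\delta}\le\omega^v+\kappa\,dd^c\zeta\lesssim R^{-1}\rho^2dd^c|y|^2$. By Lemma \ref{barrier} and Proposition \ref{move}(c), $\lambda^n|\sigma|^{-a}\lesssim R^{-n}$. If the point is not good, the left side is at least $\lambda^{-n}$. This is a contradiction.

(b) Suppose that $x_*$ is not good. Write $\Psi'=\Psi+(\zeta_0+\kappa\e_0\zeta)/(1-\lambda)=u'+\e v'$. Apply Lemma \ref{camp}(b) at the shadow of $x_*$, at a scale which is a small multiple of $\rho$. Move the resulting frame by a constant transition from a frame of level $L$. In its coordinates expand
\[
\Phi_0+v'(t_*)=A_0(b)+\RE(A_1(b)\cdot y)+g(y,b),\qquad g=O(|y|^2).
\]
By tameness, the derivatives of $A_0$ are $\lesssim1$, those of $A_1$ are $\lesssim\rho$, and $|\partial_y^2g|\lesssim\rho^2$. Up to $o(\rho^2)$, $g$ equals the corresponding remainder for $\Phi_0+\tilde\psi$ at $b=0$.

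Lemmas \ref{camp}(b) and \ref{extend} and Proposition \ref{move}(b) now give a real linear function $l(y)$, with $|l|\lesssim\rho^2$, such that $g-l\ge2c\rho^2$ on $X_b\cap\{|y|=1\}$. Also $g-l=o(\rho^2)$ at $x_*$. For a small fixed $c'>0$ put
\begin{gather*}
G=A_0+\RE(A_1\cdot y)+l+c\rho^2|y|^2,\\
\Psi''=u'+\e(G-\Phi_0)-c'|b-b_*|^2-(t_*-t).
\end{gather*}
On the parabolic boundary of $\{|y|\le1,\ |b-b_*|\le\rho^{1/2},\ t_*-\rho\le t\le t_*\}$, the function $\Psi'-\Psi''$ is strictly larger than at $(x_*,t_*)$. Hence $\varphi-(1-\lambda)\Psi''-\lambda\e h_\delta$ has its minimum off this boundary, at a regular point. There $(\partial_t+1)\varphi\le C$.

The term $c\rho^2|y|^2$ absorbs the mixed derivatives of $G$, so $\omega[\Psi'']\ge c\,dd^c|b|^2$. At the minimum we therefore have $\omega(t)\ge c\,dd^c|b|^2+\lambda\e\omega^{h_\delta}$. Also $|\sigma|\le C\rho^{c_0}$ there, by Proposition \ref{move}(c). Thus $\omega(t)^{m+n}\ge c\lambda^{-n}\e^n\Omega$, which contradicts \eqref{ma}.

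(c) For any $\Phi$ we have $\omega[(1-\lambda)\Phi+\lambda\e h_\delta]\ge(1-\lambda)\omega[\Phi]$. Apply this with $\Phi=\varphi$ and $\Phi=\Psi$. Then use \eqref{ma}, the concavity of $\log\det$, and $E+\lambda+|\cR|=o(E/R^2)$.
\end{proof}

The next lemma says that the difference between the flow and a model is, to leading order, a caloric function on the base.

\begin{lemma}\label{compact}
Take a sequence of data $(b_0,t_0,R,u)$ with $R\to0$ and $|\varphi-\Psi|\le E$ over $Q_R$. After passing to a subsequence, $(\varphi-\Psi)/E$ converges, uniformly over $Q_{R/2}$, to a function $W(b/R,s/R^2)$. It satisfies $(\partial_s-\Delta_\infty)W=0$, where $\Delta_\infty=\lim\Delta_u$.
\end{lemma}

\begin{proof}
We may assume that the closures of the sets $\{(b/R,s/R^2,(\varphi-\Psi)/E)\}$ converge in the Hausdorff sense. Let $S$ and $I$ be the largest and smallest limiting values over a given interior point, and suppose that $S>I$. Translate $(b,s)$ so that this point is the origin.

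Choose $R'\ge R^{1.01}$ with $R'/R\to0$ slowly. Over $Q_{R'}$ we have $(I-o(1))E\le\varphi-\Psi\le(S+o(1))E$. Both bounds are attained, up to $o(E)$, at points over $Q_{o(R')}$. Put $\kappa=E/R'^2\le R$.

Fix coordinate balls $\mathbb D'\Subset\mathbb D\Subset F_\reg$, and a bounded function $w$ on $F$, with bounded smooth Laplacian, such that $\Delta w=1$ outside a compact subset of $\mathbb D'$. Then $\tilde w$ is uniformly bounded. At good points outside $\mathbb D'$ we have $\Delta_\Psi(\e_0\tilde w)=1+o(1)$, and on $\mathbb D$ the form $dd^c(\e_0\tilde w)$ is bounded with respect to $\omega[\Psi]$.

\emph{Step 1: $\varphi^-$ is close to $IE$ on a set of definite measure.} Let $\theta=(S-I)/2$. Let $\vartheta$ be a cutoff function on $\mathbb D$ equal to $1$ near $\bar{\mathbb D}'$. For $|b'|\le R'/10$, $-\frac12R'^2\le s'\le-\frac14R'^2$ and $p$ in the unit ball of $\mathbb R^{2n}$, consider
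\[
\zeta=IE+\theta\kappa\Big(s-s'-|b-b'|^2+\e_0\big(C_0\tilde w+\vartheta(z)\,p\cdot z\big)\Big).
\]
Each $\zeta$ touches $\varphi^-$ from below for a first time, at a point with $|b|\le0.9R'$ and $-0.6R'^2\le s\le o(R'^2)$. At that point $\varphi^-\le(I+\theta)E$.

The contact point is good by Lemma \ref{touch}(b). Lemma \ref{touch}(c) gives $\theta\kappa\ge\partial_t\varphi^-\ge\Delta_\Psi\zeta-o(\kappa)$ there. For a large fixed $C_0$, this forces the point to lie in $\mathbb D'$.

Use the coordinates $(b,\sqrt{\e_0}z)$, in which $\omega[\Psi]$ is uniformly Euclidean. At a contact point, the real Hessian of $\varphi^--\theta\kappa\e_0C_0\tilde w$ is at least $-C\kappa$. Lemma \ref{touch}(c) then bounds its trace above by $C\kappa$, and gives $|\partial_t\varphi^-|\le C\kappa$. So the map from contact points to the parameters $(b',\sqrt{\e_0}p,s')$ has bounded Jacobian. By the area formula, the contact points fill a definite fraction of $Q_{R'}\times\mathbb D'$.

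\emph{Step 2: $\varphi^+/E\to S$ in measure on $\{|b|\le0.9R',\ -0.6R'^2\le s\le0\}\times\mathbb D'$.} Let $\bar\varphi(b,t)$ be the maximum of $\varphi^+$ on $X_b$. By Lemma \ref{touch}(a) and (c), $\bar\varphi$ is a viscosity subsolution of a uniformly parabolic Pucci equation on the base, with right side $o(\kappa)$. The weak Harnack inequality \cite{IS} shows that $\bar\varphi/E\to S$ in measure on this cylinder. To pass from $\bar\varphi$ to $\varphi^+$ we distinguish two cases.

Suppose first that $E\ge\e_0/R$. On each fiber, $(\varphi^++\Psi)/\e$ is $\omega_0$-plurisubharmonic, and the oscillation of $\Psi$ is $\lesssim\e_0$. By compactness of quasi-plurisubharmonic functions on the fibers of $X'$, the mean of $\bar\varphi-\varphi^+$ over $\mathbb D'$ is $\lesssim\e_0$. This is $o(E)$.

Suppose now that $E\le\e_0/R$. Take $(b',t')$ with $\bar\varphi\ge(S-o(1))E$, and fix $\tau>0$. Maximize
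\[
\varphi^++\tau E\big(\tilde w-c(|b-b'|^2+t'-t)/\e_0\big)
\]
over $t\le t'$, with $c$ small and fixed. At the maximum, $|b-b'|^2+t'-t\le C\e_0$ and $\varphi^+\ge(S-C\tau)E$. By Lemma \ref{touch}(a) and (c), the maximum lies in $\mathbb D'$. The operator $\partial_t-(1-\lambda)\Delta_\Psi$ is uniformly parabolic on $\mathbb D$ in the variables $(b/\sqrt{\e_0},z,t/\e_0)$. Apply the weak Harnack inequality to $(S+o(1))E-\varphi^+$. For some fixed $p>0$, its $L^p$ mean is at most $C\tau E$ on the product of $\mathbb D'$ with a cylinder of radius $\sqrt{\e_0}$ lying a time $C\e_0$ before $(b',t')$. Average over $(b',t')$ and let $\tau\to0$.

Since $\varphi^+-\varphi^-=o(E)$ on $\mathbb D'$, Steps 1 and 2 contradict each other. Hence $S=I$ everywhere, and the convergence is uniform to a continuous function $W$. Finally, apply Lemma \ref{touch} to test functions $E\zeta(b/R,s/R^2)$. It shows that $W$ is a viscosity subsolution and supersolution of the heat equation.
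\end{proof}

We can now finish the proof of Theorem \ref{main}.

\begin{proof}[Proof of (b) and (c)]
We claim that there are $\theta,R_0>0$ with the following property. Suppose that $R\le R_0$, $\theta R\ge\e_0^{1/4}$, and
\begin{equation}\label{flat}
|\varphi-\Psi|\le R^{K+1/2}\qquad\text{over }Q_R .
\end{equation}
Then \eqref{flat} holds at scale $\theta R$ for the model of a base polynomial $u'$, and the coefficients of weight $j$ in $u'-u$ are at most $CR^{K+1/2-j}$.

Otherwise take a sequence of counterexamples with $R\to0$, and let $W$ be given by Lemma \ref{compact}. Its Taylor polynomial $P$ of weight $K$ is caloric and has bounded coefficients. It satisfies $|W-P|\le C\theta^{K+1}$ on $Q_\theta$. Fix $\theta$ with $C\theta^{1/2}\le\frac12$. Let $u'$ be the base polynomial with
\[
u'(b,0)=u(b,0)+EP(b/R,0).
\]
Subtract the equations for $u$ and $u'$, and use induction on the power of $s$. Since $E/R^2\to0$, we find that $E^{-1}(u'-u)(Rb,R^2s)\to P$.

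Let $\Psi'$ be the model of $u'$ at scale $\theta R$. If $R\ge\e_0^{1/(2K+2)}$, then both $\e v$ and $\e v'$ are $o(E)$. Otherwise $\rho$ is unchanged, and $\e(v'-v)=o(E)$ by Lemma \ref{model}(b). In both cases
\[
|\varphi-\Psi'|\le\big(\tfrac12\theta^{K+1/2}+o(1)\big)E\qquad\text{over }Q_{\theta R}.
\]
This proves the claim.

Fix a small $R_1\le R_0$. By Lemma \ref{C0}, \eqref{flat} holds with $R=R_1$ and $u=u_*$ for all large $t_0$. Iterate the claim until $R$ is comparable to $\e_0^{1/4}$. We obtain \eqref{flat} at this scale, with a base polynomial whose coefficients are within $CR_1^{1/2}$ of those of $u_*$.

Now work near a compact subset of $F_\reg$, with $\hat\Psi=u+\e\hat v$ as in Lemma \ref{model}(c). In the variables $(b/\sqrt{\e_0},z,s/\e_0)$, the metrics $\e_0^{-1}\omega[\hat\Psi]$ converge smoothly on unit cylinders. The function $(\varphi-\hat\Psi)/\e_0$ is $O(\e_0^{K/4-1})$. The error of $\hat\Psi$ in the rescaled equation is $O(\e_0^{K/4-1})$ with all derivatives.

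By the inverse function theorem, there is an exact solution on a smaller cylinder at this distance from $\hat\Psi/\e_0$. The parabolic version \cite{Wa} of Savin's theorem says that a solution of a smooth, locally uniformly parabolic equation which is close in $C^0$ to a smooth solution satisfies interior $C^{2,\alpha}$ estimates. Schauder theory then bounds all derivatives of $(\varphi-\hat\Psi)/\e_0$ by $C\e_0^{K/4-1}$. In the original coordinates, at $b=0$ and $t=t_0$,
\[
|\partial^j(\varphi-\hat\Psi)|\le C\e_0^{K/4-j/2}\le C\e_0^2\qquad\text{for }j\le k+2 .
\]
The derivatives of $\hat v$ are at most $\e_0^{-1/2}$. So, along this compact set,
\[
\sum_{j\le k}\big|\partial^j(\omega(t_0)-f^*\omega_\can)\big|\le CR_1^{1/2}+C\e_0^{1/2}.
\]
The estimate is uniform for $b_0$ in a compact subset of $U\setminus\Sigma$, and $R_1$ is arbitrary. This proves (b).

At $b=s=0$, the function $\hat v$ equals $\psi$ plus terms divisible by $\e$. Hence $e^{t_0}\omega(t_0)|_F=\omega_F+O(\e_0^{1/2})$ in $C^k$, which proves (c). The last assertion of the theorem follows by letting $k\to\infty$ and exhausting $Y^\circ$.
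\end{proof}

\end{document}
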